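\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\prof}{prof}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\lev}{level}
\DeclareMathOperator{\cost}{cost}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{A Dichotomy for Robust Satisfiability of CSPs\\ with Global Cardinality Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Raghavendra and Tan used the Lasserre hierarchy to find an almost perfect bisection in any graph that has one, and proposed their method as a general approach to constraint satisfaction problems (CSPs) with global cardinality constraints. We determine, over every finite domain, which of these problems admit such an algorithm. The task is to satisfy almost all constraints with almost the prescribed cardinalities, given that some assignment with those cardinalities satisfies almost all constraints. Variables may carry weights.

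We define a decidable class of constraint languages, called \emph{sortable}, and prove the following.
\begin{itemize}
\item For every sortable language, the task is solved by rounding a globally uncorrelated Lasserre solution.
\item For every other language, the task cannot be solved in polynomial time unless $\mathrm{NP}=\mathrm{RP}$, even when all constraints can be satisfied with exactly the prescribed cardinalities.
\end{itemize}
This is the analogue, for cardinality constraints, of the Barto--Kozik characterization of robustly satisfiable CSPs. The sortable languages include some for which the exact problem is NP-hard.
\end{abstract}

\section{Introduction}

An instance of a constraint satisfaction problem consists of variables over a finite domain $D$ and constraints drawn from a fixed finite set of relations $\Gamma$, the \emph{language}. A global cardinality constraint prescribes, in addition, the fraction of the variables that take each value. Adding one to the relation $x\ne y$ gives \textsc{Max Bisection}, and adding one to $x=y$ gives \textsc{Min Bisection}.

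Without the global constraint, approximability is governed by general theorems. Raghavendra \cite{Rag08} showed that improving on one semidefinite program is Unique Games hard for every CSP. With the global constraint, the best known algorithms come from the framework of Raghavendra and Tan \cite{RT12}. One conditions a Lasserre solution until typical pairs of variables are nearly independent (see also \cite{BRS11}), and then rounds it. The framework has been very successful for individual problems \cite{RT12,ABG16}, but its reach is not understood \cite{BHPZ25}. The general hardness results of Ghoshal and Lee \cite{GL22,GL23} concern Boolean domains and assume the Small-Set Expansion Hypothesis.

\paragraph{Robust Satisfiability.}
The most basic question about a CSP in this setting is whether almost satisfiable instances can be almost satisfied efficiently. Algorithms that do so are called \emph{robust}, and their study began with Zwick \cite{Zwi98}. For ordinary CSPs, Barto and Kozik \cite{BK16} proved a conjecture of Guruswami and Zhou \cite{GZ12}: robust algorithms exist exactly for the languages of bounded width.

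Under a cardinality constraint, even the case of \textsc{Max Bisection} is nontrivial. It was settled by Guruswami et al.\ \cite{GMRSZ11}, and \cite{RT12} improved the loss to $O(\sqrt\eps)$ on instances of value $1-\eps$. In the other direction, Guruswami and Lee \cite{GL16} showed that a balance constraint rules out robust algorithms for \textsc{2-Sat} and \textsc{Horn-Sat}. Bulatov and Marx \cite{BM10} classified, over all finite domains, the languages for which the constraints and the cardinalities can both be met \emph{exactly} in polynomial time. To our knowledge, no classification of the robust problem over general domains was known.

\subsection{Our Results}

As in \cite{RT12}, the variables carry a probability distribution $W$. The \emph{profile} of an assignment $s$ is the vector $\prof(s)=(W\{x:s_x=a\})_{a\in D}$. The target profile $\mu$ is part of the input.

A relation is \emph{definable} if it can be obtained from $\Gamma$, equality and the constraints $x=a$ (for $a\in D$) by conjunction and existential quantification. A pair of distinct values $\{b,c\}$ is \emph{ordered} if some definable binary relation restricts to $\{(c,c),(c,b),(b,b)\}$ on $\{b,c\}^2$. For a binary relation $Q$, let $Q(b)=\{b':(b,b')\in Q\}$.

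\begin{definition}\label{def:sortable}
A language $\Gamma$ is \emph{sortable} if its definable relations have the following properties.
\begin{itemize}
\item[(S1)] \emph{Decomposition.} Every relation of arity at least three is the conjunction of its binary projections.
\item[(S2)] \emph{Exchange.} If $(a,c),(a,d),(b,d)\in R$, then $(b,c)\in R$ or $(c,b)\in R$.
\item[(S3)] \emph{No crossing.} The union of two equivalence relations on the same set is an equivalence relation.
\item[(S4)] \emph{Rigidity.} If $\{b,c\}$ is ordered and $Q(b),Q(c)$ are nonempty and disjoint, then $(b,b),(c,c)\in Q$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:alg}
Let $\Gamma$ be sortable. For every $\delta\in(0,1/2)$ there are $\eps=\delta^{O(1/\delta)}$ and a randomized algorithm, running in time $n^{\mathrm{poly}(1/\eps)}$ on inputs of size $n$, with the following guarantee. If some assignment of profile $\mu$ violates at most an $\eps$ fraction of the constraints, then with probability at least $2/3$ the output $s$ violates at most a $\delta$ fraction and has $\|\prof(s)-\mu\|_1\le\delta$.
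\end{theorem}

\begin{theorem}\label{thm:hard}
Let $\Gamma$ be any other language. There is a $\gamma>0$ such that, unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm achieves this guarantee with $\delta=\gamma$ and $\eps=0$.
\end{theorem}

Thus, if $\mathrm{NP}\neq\mathrm{RP}$, globally uncorrelated Lasserre solutions yield a robust algorithm whenever any method does.

Sortability is decidable. Property (S1) is equivalent to the existence of a majority polymorphism \cite{BP75}. The other properties involve only the definable binary relations, which are those preserved by all idempotent polymorphisms of arity $|D|^2$. Here are some examples.
\begin{itemize}
\item \textsc{Unique Games} over any alphabet is sortable, since every definable relation is a conjunction of unary constraints and bijections.
\item A linear order $\le$ is sortable, since every definable relation is a conjunction of inequalities between variables and constants. The exact problem is NP-hard here, already for $|D|=2$ and unweighted variables \cite{BM10}.
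\item A Boolean language is sortable exactly when it is definable from $\neq$ alone or from $\le$ alone.
\item The two relations ``equal first bits'' and ``equal second bits'' on $\{0,1\}^2$ together violate (S3). The relation $x\ne0\Rightarrow y\ne0$ on $\{0,1,2\}$ together with the transposition $(1\,2)$ violates (S4).
\end{itemize}

The loss in Theorem~\ref{thm:alg} is $\delta=O(\log\log(1/\eps)/\log(1/\eps))$, as in \cite{BK16}. We do not know whether the loss $O(\sqrt\eps)$ of \textsc{Max Bisection} is attainable for every sortable language, and we do not determine optimal approximation ratios. Theorem~\ref{thm:hard} uses one recent result from preprints, the constant-factor NP-hardness of \textsc{Densest $k$-Subgraph} \cite{OAI26,Ras26}. It is stated as Theorem~\ref{thm:dks} and is invoked only in Lemma~\ref{lem:scores}.

\section{Overview of Techniques}

\paragraph{Preserving Marginals.}
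The rounding of \cite{RT12} gives each variable the marginal distribution that the SDP assigns to it, and low correlation makes the profile concentrate. Our first phase does the same for a general domain. By (S3), the values available to a variable form a tree. The variable walks down this tree using random numbers that it shares with variables whose SDP vectors are close to its own. This handles every binary relation that is a disjoint union of complete bipartite graphs. Such relations, together with (S1) and (S3), underlie the exact algorithm of Bulatov and Marx \cite{BM10}.

\paragraph{Sorting.}
For the relation $x\le y$, the marginals cannot be preserved in this way. Doing so would meet separate cardinality constraints on two groups of variables, which is hard. Only the overall profile can be kept. Property (S2) says that a constraint left violated by the first phase is repaired by exchanging the values of its two variables, and for variables of equal weight this keeps the profile.

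Our second phase makes all exchanges at once by solving a transportation problem. The costs are read from the SDP vectors, and are chosen so that undoing a violation never raises the cost. Property (S4) ensures that variables which must move together can do so. Low correlation ensures that the groups which move together are light, and that ties in cost are rare.

\paragraph{Hardness.}
We show that each failure of sortability leads to one of three hard problems: independent set, noisy linear equations, or densest subgraph. Densest subgraph needs two separate counts, of edges and of vertices, whereas we have only one profile. We recover the two counts as two linear functions of the profile, each of which can be increased by only one side of a bipartite instance.

\section{Preliminaries}

Throughout, $q=|D|$, and implicit constants may depend on $\Gamma$. An instance consists of a list of constraints, with repetitions allowed, and a rational probability distribution $W$ on the variables. Weights may be zero.

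\paragraph{Definable Relations.}
A \emph{subuniverse} is a definable subset of $D$. We write $\gen U$ for the smallest subuniverse containing $U$, and $[a,b]=\gen{\{a,b\}}$. For binary relations, $R(U)$ is the image of $U$, $R^{-1}$ is the inverse, and
\[
R\circ Q=\{(a,c):(a,b)\in R\text{ and }(b,c)\in Q\text{ for some }b\}.
\]
These operations preserve definability. In particular, a definable relation maps subuniverses to subuniverses.

A relation $R\subseteq A\times A'$ is \emph{subdirect} if its projections are $A$ and $A'$. We view $R$ as a bipartite graph without isolated vertices, and write $(K,K')$ for the two sides of a connected \emph{component}. A pair in $(K\times K')\setminus R$ is \emph{missing}. A \emph{corner} $(a,b;c,d)$ of $R$ is a quadruple with
\[
(a,c),(a,d),(b,d)\in R,\qquad (b,c)\notin R .
\]
So (S2) states that $(c,b)\in R$ for every corner.

\paragraph{Globally Uncorrelated SDP Solutions.}
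For an instance with binary constraints, an \emph{SDP solution} assigns to every pair of variables a joint distribution of values $(X_x,X_y)$, with consistent marginals $p_x$. It also provides vectors with $\langle v_{x,a},v_{y,b}\rangle=\Pr[X_x=a,X_y=b]$. We measure mutual information in nats.

\begin{theorem}[{\cite[Theorem 4.6]{RT12}}]\label{thm:rt}
Suppose that some assignment of profile $\mu$ violates at most an $\eps$ fraction of the constraints. For every $\alpha>0$, one can find in time $n^{\mathrm{poly}(1/\alpha)}$ an SDP solution with
\[
\E_{x\sim W}p_x=\mu,\qquad \E_{x,y\sim W}I(X_x;X_y)\le\alpha ,
\]
under which a random constraint is violated with probability at most $\eps+\alpha$.
\end{theorem}

\paragraph{Densest Subgraph.}
Rashkovits derived the following from OpenAI's hardness theorem for \textsc{Uniform Sparsest Cut} \cite{OAI26}. Earlier, Khot \cite{Kho06} had ruled out an approximation scheme under a subexponential-time assumption.

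\begin{theorem}[{\cite[Theorem 2 and Section 3.7]{Ras26}}]\label{thm:dks}
There is a $\gamma_0>0$ such that the following is NP-hard. Given a graph with $N$ vertices, all of degree $12$ or $13$, and an integer $\ell$, distinguish the case that some $N/2$ vertices induce at least $\ell$ edges from the case that every $N/2$ vertices induce fewer than $(1-\gamma_0)\ell$ edges.
\end{theorem}

A random half of the vertices induces at least $N$ edges in expectation. So in the second case $\ell\geq N$, and every half induces at most $\ell-\gamma_0N$ edges.

\section{Structure of Sortable Languages}\label{sec:structure}

All relations in this section are definable. Each lemma lists the properties it uses, because the first three are also needed in Section~\ref{sec:hard}.

\begin{lemma}\label{lem:corner}
Assume (S2).
\begin{itemize}
\item[(a)] If $(a,b;c,d)$ is a corner of $R$, then $c\in[a,b]$, $b\in[c,d]$ and $(b,b),(c,c)\in R$.
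\item[(b)] Every reflexive relation on a subset of $D$ is transitive.
\item[(c)] Both sides of a component $(K,K')$ of $R$ are subuniverses. For every missing pair $(b,c)$ and every $a\in R^{-1}(c)$, there is a corner $(a,b;c,d)$.
\item[(d)] All missing pairs of $(K,K')$ lie in $C^2$, where $C=K\cap K'$, and $R\cap C^2$ is a total preorder.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Applying (S2) to $R\cap([a,b]\times[c,d])$ gives $c\in[a,b]$ and $b\in[c,d]$. The subuniverse $R(a)$ contains $c$ and $d$, and hence $b$. Now (S2) applied to $(a,b),(a,d),(b,d)$ gives $(b,b)\in R$. The same argument for $R^{-1}$ gives $(c,c)\in R$.

(b) If $(b,a),(a,c)\in R$ and $(b,c)\notin R$, then $(a,b;c,a)$ is a corner. Hence $c\in[a,b]\subseteq R(b)$, a contradiction.

(c) By (b), $R\circ R^{-1}$ is an equivalence relation. Its classes are the left sides $K$, which are therefore subuniverses. The same holds on the right. Take $d$ to be a common neighbor of $a$ and $b$.

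(d) By (c) and (a), a missing pair $(b,c)$ has $(b,b),(c,c)\in R$, so $b,c\in C$. By (c) and (S2), any $b,c\in C$, equal or not, satisfy $(b,c)\in R$ or $(c,b)\in R$. Transitivity follows from (b).
\end{proof}

A \emph{chain} is a subuniverse with a definable total preorder $\le$ that has at least two equivalence classes. We call these classes \emph{blocks}. By Lemma~\ref{lem:corner}(d), a pair is ordered exactly when its elements lie in different blocks of some chain.

\begin{lemma}\label{lem:chain}
Assume (S2), and let $c<b$ in a chain $C$.
\begin{itemize}
\item[(a)] $[c,b]=\{e\in C:c\le e\le b\}$. In particular, a subuniverse that meets two blocks contains both.
\item[(b)] If $b$ and $c$ lie in different classes of an equivalence relation $\rho$, then the class of $c$ is contained in the block of $c$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The right side is a subuniverse. If $c<e\le b$, then $(c,e;c,b)$ is a corner of $\le$, so $e\in[c,b]$. The case $c\le e<b$ follows by reversing the order.

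(b) By (a) we may assume $C=[c,b]$. Let $K$ be the class of $c$. It misses the top block, since otherwise it would contain $b$. So for $e\in K$ and $e'\in K\cap C$, the quadruple $(e',b;e,b)$ is a corner of ${\le}\circ\rho$, and $e\in[e',b]$. Taking $e'=c$ shows $K\subseteq C$. Taking $e=c$ then shows $e'\le c$ for every $e'\in K$.
\end{proof}

Assume (S3), and let $A$ be a subuniverse with $|A|\ge2$. The union of two equivalence relations on $A$, neither equal to $A^2$, is never $A^2$. Hence there is a unique largest definable equivalence relation on $A$ other than $A^2$. Its classes are proper subuniverses, which we call the \emph{children} of $A$.

\begin{lemma}\label{lem:children}
Assume (S2) and (S3). Let $R\subseteq A\times A'$ be subdirect with at least two components. Then each side of a component lies within one child. Moreover, there is a bijection between the children of $A$ and those of $A'$ such that $R$ relates only elements of corresponding children.
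\end{lemma}

\begin{proof}
The equivalence relations $R\circ R^{-1}$ and $R^{-1}\circ R$ are not full, which gives the first claim. So the children of $A$ and the children of $A'$ give two partitions of the set of components. Transporting either one along $R$ yields a definable equivalence relation on the other side that is not full. By maximality, each partition refines the other.
\end{proof}

\begin{lemma}\label{lem:rigid}
Assume (S2) and (S4). Let $\{b,c\}$ be ordered, with $b$ and $c$ on the left sides of different components of $R$. Let $(K,K')$ be the component with $c\in K$. Then $K=K'$, this set lies in the block of $c$ in the chain $[b,c]$, and $(e,e)\in R$ for all $e\in K$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:chain}(b), applied to $R\circ R^{-1}$, puts $K$ in the block of $c$. So $\{b,e\}$ is ordered for every $e\in K$, and (S4) gives $(b,b),(e,e)\in R$. Thus $K\subseteq K'$, and $b,c$ also lie on the right sides of different components. The same argument for $R^{-1}$ gives $K'\subseteq K$.
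\end{proof}

\paragraph{Ranges and Bridges.}
From now until Section~\ref{sec:hard}, $\Gamma$ is sortable. The following notions describe how far the second phase may move a value.

\begin{definition}\label{def:range}
Let $A$ be a subuniverse and $s\in A$. The \emph{range} $M$ of $(A,s)$ is the connected component of $s$ in the graph on $A$ whose edges are the ordered pairs. If $|M|\ge2$, the \emph{base} of $(A,s)$ is the intersection of $M$ with the child of $\gen M$ that contains $s$.

A pair $(g,h)\in M^2$ is a \emph{bridge} of $M$ if there are disjoint subuniverses $U\ni g$ and $U'\ni h$ that cover $M$, such that $g,h\in[u,u']$ for all $u\in U\cap M$ and $u'\in U'\cap M$. For any $g,h\in D$, put
\[
N_{gh}=\{a\in D: h\notin[a,g]\}.
\]
\end{definition}

If $(g,h)$ is a bridge then so is $(h,g)$. The definition gives $U\cap M=N_{gh}\cap M$ and $U'\cap M=N_{hg}\cap M$. We call these two sets the \emph{sides} of the bridge. Note also that a chain in $A$ which meets $M$ is contained in $M$.

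\begin{lemma}\label{lem:bridge}
Let $c<b$ in a chain $C\subseteq M$. If $(g,h)$ is a bridge of $M$ with $b\in N_{gh}$ and $c\notin N_{gh}$, then $g$ and $h$ lie in consecutive blocks of $C$, and $c\le h<g\le b$.
\end{lemma}

\begin{proof}
Suppose a block met both $U$ and $U'$. Any other block meets one of them, say $U$. Then $U$ contains the first block by Lemma~\ref{lem:chain}(a), a contradiction. So each block lies in $U$ or in $U'$. As $b\in U$ and $c\in U'$, there are $u\in U$ and $u'\in U'$ in consecutive blocks with $c\le u'<u\le b$. Since $g,h\in[u',u]$, the claim follows.
\end{proof}

The analysis of the second phase rests on the next lemma.

\begin{lemma}\label{lem:main}
Let $R\subseteq A\times A'$ be subdirect, let $(K,K')$ be a component, and let $s\in K$ and $s'\in K'$. Let $M$ and $M'$ be the ranges of $(A,s)$ and $(A',s')$. One of the following holds.
\begin{itemize}
\item \emph{Tied case.} $M=M'$, $|M|\ge2$, and $(a,a)\in R$ for all $a\in M$. The two bases are the same set $B$. Both $R$ and $R^{-1}$ map $B$ into $B$, and map $N_{gh}$ into $N_{gh}$ for every bridge $(g,h)$ of $M$.
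\item \emph{Free case.} For every $(b,c)\in(M\times M')\setminus R$, the set $\Pi$ of bridges $(g,h)$ with $b\in N_{gh}$ and $c\notin N_{gh}$ is nonempty and is the same for $M$ and $M'$. Moreover $b,c\in M\cap M'$, and every $(g,h)\in\Pi$ satisfies
\[
R(N_{gh})\subseteq N_{gh},\qquad R^{-1}(N_{hg})\subseteq N_{hg}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Suppose first that $M\subseteq K$ and $M'\subseteq K'$.} We verify the free case. A pair $(b,c)\in(M\times M')\setminus R$ is missing. So $c<b$ in the chain $C=K\cap K'$, and $C\subseteq M\cap M'$.

Take $g,h$ in consecutive blocks with $c\le h<g\le b$. Put $U=\{e\in C:e\ge g\}$ and $U'=R^{-1}(h)$. By Lemma~\ref{lem:corner}(d), these subuniverses partition $K$. For $u\in U$ the pair $(u,h)$ is missing. Lemma~\ref{lem:corner}(a,c) and Lemma~\ref{lem:chain}(a) then give
\begin{equation}\label{eq:gate}
h\in[u',u]\quad\text{and}\quad g\in[h,u]\subseteq[u',u]\qquad\text{for all }u\in U,\ u'\in U'.
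\end{equation}
So $(g,h)$ is a bridge of $M$ with $b\in N_{gh}$ and $c\notin N_{gh}$. By Lemma~\ref{lem:bridge}, every such bridge arises in this way.

Next let $(a,a')\in R$ and $h\in[a',g]$. The subuniverse $R([a,g])$ contains $a'$ and $g$, and hence $h$. So $[a,g]$ contains some $u'\in U'$, and \eqref{eq:gate} with $u=g$ gives $h\in[a,g]$. This proves $R(N_{gh})\subseteq N_{gh}$. Repeating the argument for $R^{-1}$, with the order reversed, yields the same set $\Pi$ for $M'$ and the inclusion $R^{-1}(N_{hg})\subseteq N_{hg}$.

\smallskip
\emph{Otherwise, by symmetry, suppose $M\not\subseteq K$.} We verify the tied case. Let $(L,L')$ be any component such that $L$ meets $M$. Since $M$ is connected and meets two components, there is an ordered pair $\{b_L,c\}\subseteq M$ with $c\in L$ and $b_L\notin L$. By Lemma~\ref{lem:rigid}, $L=L'$, the relation $R$ is reflexive on $L$, and $L$ lies in the block of $c$ in $[b_L,c]$. In particular $L\subseteq M$.

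So $M$ is a union of such sets $L=L'$. It is contained in $A'$ and contains $s'$, whence $M\subseteq M'$. Then $M'\not\subseteq K'$, and symmetry gives $M=M'$.

The relation $R\circ R^{-1}$ is not full on $\gen M$, so each $L$ lies within one child of $\gen M$. As $s,s'\in K$, the two bases coincide. This base is a union of sets $L=L'$, so $R$ and $R^{-1}$ preserve it.

Finally, let $(g,h)$ be a bridge of $M$. Some ordered pair has its elements on opposite sides of this bridge, so $\{g,h\}$ is ordered by Lemma~\ref{lem:bridge}. If $g$ and $h$ were in the same set $L$, we would have $h\in[b_L,g]$ and $g\in[b_L,h]$, and $b_L$ would be on neither side. So they are in different components.

Let $(a,a')\in R$ and $h\in[a',g]$. As before, $[a,g]$ contains some $e$ with $(e,h)\in R$. By Lemma~\ref{lem:rigid}, $e$ is in the block of $h$ in $[g,h]$. Hence $h\in[e,g]\subseteq[a,g]$. This proves $R(N_{gh})\subseteq N_{gh}$, and the argument for $R^{-1}$ is the same.
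\end{proof}

\section{Rounding Scheme for Sortable Languages}

By (S1) we may replace each constraint by its binary projections. We write a unary constraint $U(x)$ as the constraint $U\times U$ on $(x,x)$. By repeating projections, we arrange that every original constraint produces the same number of new ones. The fraction violated by an assignment then does not increase, and decreases by at most a constant factor. So we assume that all constraints are definable binary relations.

Let $J$ be a large integer, $\beta=1/J$ and $\eps=\beta^{15J}$. Apply Theorem~\ref{thm:rt} with $\alpha=\eps$.

\paragraph{Discretizing the SDP Solution.}
We discard small probabilities at a random scale and hash the vectors. Both devices are familiar from robust algorithms for ordinary CSPs \cite{Zwi98,BK16}. Choose $t$ uniformly from $\{\beta^7,\beta^{14},\dots,\beta^{7J}\}$, and put
\[
H_x=\{a:p_x(a)\ge t\},\qquad A_x=\gen{H_x},\qquad v_{x,U}=\sum_{a\in U\cap H_x}v_{x,a}\quad(U\subseteq D).
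\]
The vector $v_{x,U}$ is \emph{nontrivial} if $\emptyset\ne U\cap H_x\ne H_x$. Choose a standard Gaussian vector $\xi$ and uniform $\omega_1,\omega_2\in[0,1]$, and put
\[
\cell(v)=\Big\lfloor\frac{\langle\xi,v\rangle}{\beta^2\sqrt t}+\omega_1\Big\rfloor,\qquad
\lev(v)=\Big\lfloor\frac{\|v\|^2}{\beta^6t}+\omega_2\Big\rfloor .
\]
Two vectors at distance $\Delta$ lie in different cells with probability at most $\Delta/(\beta^2\sqrt t)$. They lie in the same cell with probability at most $\beta^2\sqrt t/\Delta$.

Call a variable $x$ \emph{regular} if the vectors $v_{x,U}$, for $U\subseteq H_x$, lie in distinct cells. Their pairwise distances are at least $\sqrt t$, so $x$ is regular with probability $1-O(\beta^2)$.

\subsection{Rounding Scheme}

\begin{algorithm}[Sampling]\label{alg:sample}
For each finite set of integers $\kappa$ that occurs below, choose an independent uniform $\tau_\kappa\in[0,1]$. For each variable $x$, start from $U=H_x$ and repeat the following while $|U|\ge2$.
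\begin{enumerate}
\item Let $U_1,\dots,U_m$ be the nonempty intersections of $U$ with the children of $\gen U$, listed in increasing order of $\cell(v_{x,U_i})$. Let the \emph{key} $\kappa$ be the set of these cells.
\item Divide $[0,1]$ into consecutive intervals of lengths $p_x(U_i)/p_x(U)$. Replace $U$ by the set $U_i$ whose interval contains $\tau_\kappa$.
\end{enumerate}
Let $s_x$ be the remaining value.
\end{algorithm}

In every step $m\ge2$, because $U$ generates $\gen U$. So keys consist of cells of nontrivial vectors.

Let $M_x$ be the range of $(A_x,s_x)$. If $|M_x|\geq 2$, let $B_x$ be its base, and otherwise put $B_x=\emptyset$.

\begin{algorithm}[Sorting]\label{alg:sort}
For $g,h\in D$ and each cell $j$ that occurs, choose $r(g,h,j)$ independently and uniformly from the multiples of $\beta^2$ in $[0,1)$. Put
\[
S_{gh}(x)=\lev(v_{x,N_{gh}})+r\big(g,h,\cell(v_{x,N_{gh}})\big).
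\]
\begin{enumerate}
\item A value $a\in M_x$ is \emph{allowed} for $x$ unless some bridge $(g,h)$ of $M_x$ has $a\notin N_{gh}$ and $H_x\subseteq N_{gh}$. Its cost is
\[
\cost_x(a)=\sum_{\text{bridges }(g,h)\text{ of }M_x:\ a\notin N_{gh}}S_{gh}(x).
\]
\item Put two variables in the same \emph{group} if they have the same range, the same allowed values, the same costs and the same $\cell(v_{x,B_x})$.
\item For each group $G$, find a distribution $f_G$ on its allowed values, so as to
\[
\text{minimize }\sum_GW(G)\E_{a\sim f_G}\cost_G(a)\qquad\text{subject to }\sum_GW(G)f_G=\prof(s).
\]
Let $\lambda\in\mathbb R^D$ be an optimal dual vector for the profile constraint. Let $O_G$ be the set of allowed values that minimize $\cost_G(a)-\lambda(a)$.
\item Call $G$ \emph{exceptional} if $O_G$ has two values on opposite sides of a bridge. An exceptional group picks the first element of $O_G$ in a fixed ordering of $D$. Every other group independently picks a value from $f_G$. Output the assignment $s^*$ that gives each variable the value picked by its group.
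\end{enumerate}
\end{algorithm}

The value $s_x$ lies in $H_x$, so it is allowed for $x$. Hence the linear program is feasible. By complementary slackness, $f_G$ is supported on $O_G$ whenever $W(G)>0$. For groups of weight zero, we replace $f_G$ by any distribution on $O_G$.

\subsection{Analysis of the Value}

Fix a constraint on $(x,y)$. Let $R$ be its relation intersected with $A_x\times A_y$, and let $P=R\cap(H_x\times H_y)$. The constraint is \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] $P$ is subdirect in $H_x\times H_y$. Consequently $R$ is subdirect in $A_x\times A_y$.
\item[(G2)] Whenever $U\subseteq H_x$, $V\subseteq H_y$ and $P(U)\subseteq V$, either $\lev(v_{x,U})<\lev(v_{y,V})$, or the two vectors have the same level and the same cell. The same holds for $P^{-1}$, with $x$ and $y$ exchanged.
\item[(G3)] $s_x$ and $s_y$ lie on the two sides of one component of $R$.
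\end{itemize}
By (G2), if $P(U)\subseteq V$ and $P^{-1}(V)\subseteq U$, then $v_{x,U}$ and $v_{y,V}$ have the same level and the same cell.

\begin{lemma}\label{lem:good}
The expected fraction of constraints that are not good is $O(\beta)$.
\end{lemma}

\begin{proof}
Put $\eta=\beta^7t$. By Markov's inequality, all but a $\beta$ fraction of the constraints are violated by the SDP solution with probability at most $\beta^{7J+7}\le\eta$. Fix one of these. The intervals $[\eta,t)$ are disjoint for the $J$ choices of $t$. So with probability at least $1-2q\beta$, no entry of $p_x$ or $p_y$ lies in $[\eta,t)$. Fix such a $t$. Then
\begin{equation}\label{eq:clean}
\Pr[(X_x,X_y)\notin P]\le(2q+1)\eta<t,
\end{equation}
which implies (G1).

For (G2), write $u=v_{x,U}$ and $v=v_{y,V}$. By \eqref{eq:clean}, $0\le\|u\|^2-\langle u,v\rangle\le O(\eta)$. Therefore
\[
\|v\|^2\ge\|u\|^2-O(\eta),\qquad \|u-v\|^2\le\|v\|^2-\|u\|^2+O(\eta).
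\]
If $\|v\|^2-\|u\|^2\ge\beta^6t$, then $\lev(u)<\lev(v)$. Otherwise $\|u-v\|=O(\beta^3\sqrt t)$, and the cells differ with probability $O(\beta)$. Also $\lev(u)>\lev(v)$ with probability $O(\eta/(\beta^6t))=O(\beta)$. A union bound over $U$ and $V$ gives (G2).

For (G3), assume (G1) and (G2), and that $x$ and $y$ are regular. We run Algorithm~\ref{alg:sample} for $x$ and $y$ in parallel, with current sets $U$ and $V$. We maintain $P(U)=V$ and $P^{-1}(V)=U$, which holds at the start. Once $U$ lies within one component of $R$, the set $V$ lies within the same component, and (G3) follows.

Until then, $R\cap(\gen U\times\gen V)$ is subdirect with at least two components. Lemma~\ref{lem:children} matches the parts $U_i$ with the parts $V_i$ so that $P(U_i)=V_i$ and $P^{-1}(V_i)=U_i$. Matched parts have equal cells by (G2). So the two variables use the same key and list their parts in the same order. By \eqref{eq:clean}, the lengths of corresponding intervals differ by $O(\eta/t)$. A union bound over the possible sets $U$ shows that, with probability $1-O(\beta)$, they choose matched parts at every step.
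\end{proof}

\begin{lemma}\label{lem:sat}
The assignment $s^*$ satisfies every good constraint.
\end{lemma}

\begin{proof}
By (G1) and (G3), Lemma~\ref{lem:main} applies to $R$, $s_x$ and $s_y$.

In the tied case, $x$ and $y$ have the same range. By (G1) they have the same allowed values. By (G2) they have the same costs, and $\cell(v_{x,B_x})=\cell(v_{y,B_y})$. So they are in one group and receive the same value $a\in M_x$, and $(a,a)\in R$.

In the free case, suppose $(b,c)=(s^*_x,s^*_y)\notin R$, and let $\Pi$ be as in Lemma~\ref{lem:main}.

We claim that $c$ is allowed for $x$. If not, some bridge $(g,h)$ of $M_x$ has $c\notin N_{gh}\supseteq H_x$. Since $b$ is allowed for $x$, we have $b\in N_{gh}$, so $(g,h)\in\Pi$. Then $H_y=P(H_x)\subseteq N_{gh}$, and $c$ is not allowed for $y$, a contradiction. Symmetrically, $b$ is allowed for $y$.

For $z\in\{x,y\}$ we have
\[
\cost_z(b)-\cost_z(c)=\sum_{(g,h)\in\Pi}\big(S_{hg}(z)-S_{gh}(z)\big).
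\]
Lemma~\ref{lem:main} and (G2) give $S_{gh}(x)\le S_{gh}(y)$ and $S_{hg}(y)\le S_{hg}(x)$ for $(g,h)\in\Pi$. Since $x$ picked $b$ and $y$ picked $c$,
\[
\lambda(b)-\lambda(c)\ \ge\ \cost_x(b)-\cost_x(c)\ \ge\ \cost_y(b)-\cost_y(c)\ \ge\ \lambda(b)-\lambda(c).
\]
So equality holds throughout, and both $b$ and $c$ are minimizers for both groups. As $\Pi\neq\emptyset$, both groups are exceptional. The choice of $x$ then shows that $b$ precedes $c$ in the fixed ordering, while the choice of $y$ shows the opposite.
\end{proof}

\subsection{Analysis of the Balance}

Call two variables \emph{distant} if no nontrivial vector of either one shares a cell with any vector $v_{\cdot,U}$ of the other.

\begin{lemma}\label{lem:distant}
Independent $x,y\sim W$ are distant with probability $1-O(\beta^2)$, taken also over the choice of $t$ and the cells.
\end{lemma}

\begin{proof}
We have $I(X_x;X_y)\le t^2/16$ except with probability $16\eps/t^2\le\beta^2$. By Pinsker's inequality, the law of $(X_x,X_y)$ is then within total variation distance $t/4$ of $p_x\times p_y$.

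Let $U\subseteq H_x$ and $V\subseteq H_y$, with $v_{x,U}$ nontrivial. Then $t\le p_x(U)\le1-t$. Under $p_x\times p_y$, exactly one of the events $X_x\in U$ and $X_y\in V$ occurs with probability at least $t$. Hence $\|v_{x,U}-v_{y,V}\|^2\ge3t/4$, and the two vectors share a cell with probability $O(\beta^2)$. A union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lem:balance}
$\E\|\prof(s^*)-\mu\|_1=O(\beta)$.
\end{lemma}

\begin{proof}
\emph{Sampling.} Condition on $t$ and the cells. A regular variable uses a different key at each step, so $s_x$ has law $p_x$ conditioned on $H_x$. This law is within $2qt$ of $p_x$ in $\ell_1$. Distant variables use disjoint sets of keys, so their values are independent. Thus each coordinate of $\prof(s)$ has conditional variance at most the $W\times W$ measure of the pairs that are not distant. Averaging over $t$ and the cells, and using Lemma~\ref{lem:distant}, we get $\E\|\prof(s)-\mu\|_1=O(\beta)$.

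\emph{Exceptional groups.} Condition also on $s$, and fix $b,c\in D$. Call $x$ \emph{eligible} if $b$ and $c$ are allowed for $x$ and lie on opposite sides of a bridge $(g,h)$ of $M_x$. This does not depend on $r$. Put $\Delta_x=\cost_x(b)-\cost_x(c)$.

Orient the bridge so that $s_x\in N_{gh}$. One of $b,c$ lies outside $N_{gh}$ and is allowed, so $H_x\not\subseteq N_{gh}$. Thus $v_{x,N_{gh}}$ is nontrivial. The random number $r(g,h,\cell(v_{x,N_{gh}}))$ occurs in $\Delta_x$ with coefficient $\pm1$. If $y$ is eligible and distant from $x$, it does not occur in $\Delta_y$, and so $\Pr[\Delta_x=\Delta_y]\le\beta^2$.

Let $Z_{bc}$ be the set of eligible $x$ with $\Delta_x=\lambda(b)-\lambda(c)$. Whatever $\lambda$ is, $W(Z_{bc})^2$ is at most the measure of the eligible pairs with $\Delta_x=\Delta_y$. By Lemma~\ref{lem:distant}, $\E W(Z_{bc})^2=O(\beta^2)$. Every exceptional group lies in some $Z_{bc}$, so the expected total weight of these groups is $O(\beta)$.

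\emph{Other groups.} If every group picked its value from $f_G$, the expected profile would be exactly $\prof(s)$. Each coordinate would have variance at most $\sum W(G)^2$, summed over the groups whose range has at least two values.

For $x$ in such a group, $v_{x,B_x}$ is nontrivial. Indeed $s_x\in B_x\cap H_x$, and $H_x\subseteq B_x$ would put $A_x\supseteq M_x$ inside one child of $\gen{M_x}$. So two variables of the group are never distant, and the sum has expectation $O(\beta^2)$. Together with the bound on the exceptional groups, this gives $\E\|\prof(s^*)-\prof(s)\|_1=O(\beta)$.
\end{proof}

\subsection{Wrapping Up}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Lemmas~\ref{lem:good}, \ref{lem:sat} and~\ref{lem:balance}, the violated fraction and the error in the profile both have expectation $O(\beta)$. Take $J=\lceil C/\delta\rceil$ for a large constant $C$, and apply Markov's inequality. Then $\eps=\beta^{15J}=\delta^{O(1/\delta)}$. The running time is dominated by Theorem~\ref{thm:rt}.
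\end{proof}

\section{Hardness for All Other Languages}\label{sec:hard}

\begin{definition}
A language is \emph{hard} if, for some $\gamma>0$, a polynomial-time reduction maps each \textsc{3-Sat} formula to an instance and a list $\mathcal P$ of profiles with the following properties. The weights have a polynomially bounded common denominator, and:
\begin{itemize}
\item \emph{Completeness.} If the formula is satisfiable, some assignment with profile in $\mathcal P$ satisfies every constraint.
\item \emph{Soundness.} Otherwise, every assignment that violates at most a $\gamma$ fraction of the constraints has profile at $\ell_1$ distance more than $\gamma$ from $\mathcal P$.
\end{itemize}
\end{definition}

A hard language satisfies the conclusion of Theorem~\ref{thm:hard}, since one could run the algorithm on every target in $\mathcal P$ and check its outputs. Only polynomially many profiles have a given denominator of polynomial size, so we may describe $\mathcal P$ by linear inequalities. The next lemma is proved in Appendix~\ref{app:closure}.

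\begin{lemma}\label{lem:closure}
Let $\Gamma'$ be a finite set of relations definable from $\Gamma$, and let $S\subseteq D$. If the restriction of $\Gamma'$ to $S$ is hard as a language over $S$, then $\Gamma$ is hard.
\end{lemma}

\subsection{Three Sources of Hardness}

Let $\mathrm{NAND}=\{00,01,10\}$.

\begin{lemma}\label{lem:boolean}
The Boolean languages $\{\mathrm{NAND}\}$ and $\{x\oplus y\oplus z=0\}$ are hard.
\end{lemma}

\begin{proof}
In bounded-degree graphs, the independence number is NP-hard to approximate within some constant fraction of the number of vertices \cite{PY91,ALMSS98}. This gives the first claim, because each violated edge is repaired by removing one vertex.

The second language defines all linear equations. Take a system of three-variable equations for which it is NP-hard to tell whether at least $0.9$ or at most $0.6$ of them can be satisfied \cite{Has01}. Add a new error variable to each equation, and spread all the weight uniformly over the error variables. Let $\mathcal P$ consist of the profiles in which $1$ has mass at most $0.1$. Both properties hold with $\gamma=0.1$.
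\end{proof}

In the next lemma, a function on $D$ is extended to tuples by summing over the entries.

\begin{lemma}\label{lem:scores}
Let $A\subseteq D$ and $B\subseteq D^k$, and let $R\subseteq A\times B$ be definable, with a corner $(a,b;c,d)$. Let $b\in A_1\subseteq A$ and $c\in B_1\subseteq B$, with $R\cap(A_1\times B_1)=\emptyset$. Suppose $\varphi,\psi:D\to\mathbb Q$ satisfy
\[
\begin{aligned}
\varphi&\le\varphi(a)+\mathbf 1_{A_1},&\qquad \psi&\le\psi(a)&&\quad\text{on $A$, with equalities at $b$},\\
\varphi&\le\varphi(d),&\psi&\le\psi(d)+\mathbf 1_{B_1}&&\quad\text{on $B$, with equalities at $c$}.
\end{aligned}
\]
Then $\Gamma$ is hard.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closure} it suffices to show that $\{R\}$ is hard. Take a graph from Theorem~\ref{thm:dks}, with $N$ vertices and $m$ edges. Introduce one variable for each edge and a $k$-tuple of variables for each vertex. Impose $R$ on every incident edge--vertex pair. The edge variables share weight $1/(k+1)$ equally, and the vertex variables share the rest equally. Let $\mathcal P$ consist of the profiles $\mu$ with
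\[
(k+1)\langle\varphi,\mu\rangle\ge\varphi(a)+\varphi(d)+\ell/m,\qquad
(k+1)\langle\psi,\mu\rangle\ge\psi(a)+\psi(d)+1/2 .
\]
For an assignment of profile $\mu$, the quantity $(k+1)\langle\varphi,\mu\rangle$ is the average of $\varphi$ over the edges plus its average over the vertices. The same holds for $\psi$.

\emph{Completeness.} Let $N/2$ vertices induce at least $\ell$ edges. Assign $d$ to these vertices and $c$ to the others. Assign $b$ to the induced edges and $a$ to the others. Every constraint holds, and the profile is in $\mathcal P$.

\emph{Soundness.} Suppose an assignment violates at most a $\gamma$ fraction of the constraints and has profile within $\gamma$ of $\mathcal P$. As the degrees are $12$ or $13$, all but an $O(\gamma)$ fraction of the edges have values in $A$, and all but an $O(\gamma)$ fraction of the vertices have values in $B$. The inequality for $\varphi$ shows that at least $\ell-O(\gamma)N$ edges have values in $A_1$. The inequality for $\psi$ shows that at most $(1/2+O(\gamma))N$ vertices have values outside $B_1$.

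An incidence between $A_1$ and $B_1$ is a violated constraint, so the latter vertices induce at least $\ell-O(\gamma)N$ edges. Adjusting their number to $N/2$ loses only $O(\gamma)N$ more. For $\gamma$ small enough, this excludes the second case of Theorem~\ref{thm:dks}.
\end{proof}

\subsection{Deriving the Four Properties}

In this subsection $\Gamma$ is any language that is not hard. By Lemma~\ref{lem:closure}, no restriction of definable relations to a subset of $D$ is hard. So each lemma below, once proved, applies to these restrictions as well.

\begin{lemma}\label{lem:S2}
$\Gamma$ satisfies (S2).
\end{lemma}

\begin{proof}
Let $(a,b;c,d)$ be a corner of $R$. Note that $a\ne b$ and $c\ne d$. In the first two steps we restrict the domain to $\{a,b,c,d\}$, put $A=R^{-1}(d)$ and $B=R(a)$, and replace $R$ by $R\cap(A\times B)$. The corner remains a corner.

\emph{Step 1: every corner has $b\ne c$.} Suppose $b=c$. If $a=d$, then $R$ is NAND on $\{a,b\}$, contrary to Lemma~\ref{lem:boolean}. So $a,b,d$ are distinct. Put
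\[
A_1=A\setminus\{a\},\quad B_1=B\setminus\{d\},\quad \varphi=-\mathbf 1_{\{a\}},\quad \psi=-\mathbf 1_{\{d\}}.
\]
These satisfy the inequalities of Lemma~\ref{lem:scores}. So $R$ meets $A_1\times B_1$, and contains one of $(b,a)$, $(d,b)$, $(d,a)$.
\begin{itemize}
\item If $(b,a)\in R$, then $a\in B$, so $(a,a)\in R$. Hence $R$ is NAND on $\{a,b\}$.
\item If $(d,b)\in R$, then $d\in A$, so $(d,d)\in R$. Hence $R$ is NAND on $\{d,b\}$.
\item Otherwise $(d,a),(a,a)\in R$ and $R(b)=\{d\}$. Then $R\circ R$ contains $(a,a),(a,b),(b,a)$ but not $(b,b)$, so it is NAND on $\{a,b\}$.
\end{itemize}
Each case is a contradiction.

\emph{Step 2: every corner has $(a,b)\in R$.} Suppose $b\notin B$. Put $A_1=\{b\}$, $B_1=\{c\}$ and $\varphi=\mathbf 1_{\{b\}}$. If $c\notin A$, then Lemma~\ref{lem:scores} applies with $\psi=\mathbf 1_{\{c\}}$.

If $c\in A$, then $(a,c),(a,d),(c,d)\in R$, and Step 1 gives $(c,c)\in R$. Thus $(c,b;c,d)$ is a corner. Restrict the domain further to $\{b,c,d\}$, so that $B=\{c,d\}$. Lemma~\ref{lem:scores} applies to the new corner with $\psi=-\mathbf 1_{\{d\}}$. Both cases contradict the assumption on $\Gamma$.

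\emph{Step 3.} By Step 2 we have $(a,b)\in R$, and then $(b,b)\in R$ by Step 1. So $(b,c;b,a)$ is a corner of $R^{-1}$. Step 2 for this corner gives $(b,c)\in R^{-1}$, that is, $(c,b)\in R$.
\end{proof}

\begin{lemma}
$\Gamma$ satisfies (S3).
\end{lemma}

\begin{proof}
Otherwise there are equivalence relations $\rho,\sigma$ on one set, and values with $(a,b)\in\rho$, $(b,c)\in\sigma$ and $(a,c)\notin\rho\cup\sigma$. Restrict both relations to $\{a,b,c\}$. Their classes become $\{a,b\},\{c\}$ and $\{a\},\{b,c\}$. The composition of the restrictions is reflexive, and contains $(c,b)$ and $(b,a)$ but not $(c,a)$. This contradicts Lemmas~\ref{lem:S2} and~\ref{lem:corner}(b) for the restricted language.
\end{proof}

\begin{lemma}
$\Gamma$ satisfies (S4).
\end{lemma}

\begin{proof}
Let $\{b,c\}$ and $Q$ be as in (S4). By symmetry, it suffices to derive a contradiction from $(b,b)\notin Q$. Order the chain $C=[b,c]$ so that $c<b$, and let $T\ni b$ be its top block. Replace $Q$ by $Q\cap(C\times D)$, whose left projection is $C$.

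By Lemma~\ref{lem:chain}(b), the class of $c$ under $Q\circ Q^{-1}$ misses $T$. The same lemma, with the order reversed, then shows that the class of every $w\in T$ lies in $T$.

We claim that $Q\subseteq T^2\cup(C\setminus T)^2$. Let $(u,u'),(w,w')\in Q$ with $u\notin T$ and $w\in T$. Then $(u,w;u',w')$ is a corner of $R={\le}\circ Q$. Lemma~\ref{lem:corner}(a) gives
\[
u'\in[u,w]\subseteq C,\qquad (u',u')\in R,\qquad w\in[u',w'].
\]
If $u'\in T$, then $w\le u'$ and so $(w,u')\in R$, which is false. Hence $u'\in C\setminus T$. With the order reversed, the same argument shows that $Q$ maps every element outside the bottom block into $C$. So $w'\in C$. Finally, $C\setminus T$ is a subuniverse that contains $u'$ but not $w$, so $w\in[u',w']$ forces $w'\in T$. This proves the claim.

Among the pairs in $Q\cap T^2$, let $d^*$ have the fewest entries different from $b$. Let $j$ be this number. Then $j\ge1$, because $(b,b)\notin Q$. Let $c^*\in Q$ have first entry $c$. We apply Lemma~\ref{lem:scores} with $k=2$, $A=C$, $B=Q$, and the relation
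\[
\{(e,(u,u')):e\le u,\ (u,u')\in Q\}.
\]
It has the corner $(c,b;c^*,d^*)$. Put
\[
A_1=T,\qquad B_1=Q\setminus T^2,\qquad \psi=-\tfrac1j\mathbf 1_{T\setminus\{b\}},\qquad \varphi=\mathbf 1_T+2\psi .
\]
On $A$ we have $\varphi\le\mathbf 1_T$ and $\psi\le0$, with equalities at $b$ and $c$. On $B_1$ both functions vanish. On $Q\cap T^2$ we have $\varphi\le0$ and $\psi\le-1$, with equalities at $d^*$. So Lemma~\ref{lem:scores} shows that $\Gamma$ is hard, a contradiction.
\end{proof}

\begin{lemma}
$\Gamma$ satisfies (S1).
\end{lemma}

\begin{proof}
Suppose a tuple lies outside a definable relation but is consistent with all of its binary projections. Project to a minimal set of coordinates on which the tuple is excluded. This set has at least three coordinates. Fix all but three of them to the values of the tuple. We obtain a definable ternary relation $R$ with
\begin{equation}\label{eq:tern}
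(a,b,c)\notin R,\qquad (a',b,c),\ (a,b',c),\ (a,b,c')\in R .
\end{equation}
We may assume $R\subseteq A\times B\times C$, where $A=[a,a']$, $B=[b,b']$ and $C=[c,c']$. Let $R_1,R_2,R_3$ be the binary relations obtained by fixing the first coordinate to $a$, the second to $b$, or the third to $c$, respectively. All three are subdirect.

\emph{Step 1.} We show that, for any $R$ satisfying \eqref{eq:tern}, the values $a$ and $b$ are not on the two sides of one component of $R_3$. By symmetry, the same then holds for $b,c$ in $R_1$ and for $a,c$ in $R_2$.

Suppose $(a,b)$ is a missing pair of $R_3$. By Lemma~\ref{lem:corner}, $\{a,b\}$ is ordered and $(a,a,c),(b,b,c)\in R$. Let $Z=\{z:(a,b,z)\in R\}$. This is a nonempty subuniverse that avoids $c$. We have $R_2(a)=Z$ and $c\in R_2(b)$.
\begin{itemize}
\item If $R_2(a)$ and $R_2(b)$ are disjoint, (S4) gives $a\in Z$ and $b\in R_2(b)$. So $b\notin Z$.
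\item If they share a value $d$, then $(b,a;c,d)$ is a corner of $R_2$. Lemma~\ref{lem:corner}(a) gives $a\in Z$ and $c\in[a,b]$. Since $c\notin Z$, again $b\notin Z$.
\end{itemize}
We also have $R_1(b)=Z$ and $c\in R_1(a)$. The same reasoning gives $b\in Z$, a contradiction.

\emph{Step 2.} By Step 1, each $R_i$ has at least two components, so Lemma~\ref{lem:children} applies to it. Let $B_0$ be the child of $B$ containing $b$, and $C_0$ the child of $C$ containing $c$. Then $R_3(a')\subseteq B_0$ and $R_2(a')\subseteq C_0$. Since $c$ and $c'$ generate $C$, we have $c'\notin C_0$. As $(b,c')\in R_1$, the relation $R_1$ does not meet $B_0\times C_0$. Define
\[
Q(x_1,x_2,x_3)\iff\exists y,z:\ R(x_1,y,c)\wedge R(x_2,b,z)\wedge R(x_3,y,z).
\]
Restrict $Q$ to $\{a',a\}$, writing $0$ for $a'$ and $1$ for $a$. By \eqref{eq:tern}, it contains $000$, $101$ and $011$. It does not contain $001$, because a witness $(y,z)$ would lie in $R_1\cap(B_0\times C_0)$.

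So this Boolean relation satisfies \eqref{eq:tern}, with excluded tuple $001$. Step 1, applied to the restricted language, excludes $111$, $100$ and $010$. Thus the relation is $\{000,101,011\}$ or $\{000,101,011,110\}$. The first projects to NAND on its first two coordinates, and the second is $x\oplus y\oplus z=0$. Both contradict Lemma~\ref{lem:boolean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By the last four lemmas, every language that is not hard is sortable. Hence every language that is not sortable is hard.
\end{proof}

\appendix

\section{Reductions between Languages}\label{app:closure}

Bulatov and Marx \cite{BM10} use analogous reductions for the exact problem. Here we must also keep a constant gap.

\begin{proof}[Proof of Lemma~\ref{lem:closure}]
\emph{Enlarging the domain.} Take a reduction for the restricted language, with weights $W$, list $\mathcal P$ and gap $\gamma\le1$. Read its constraints as constraints from $\Gamma'$ over $D$, and let $k$ bound their arity. Let $W_0$ be the law of a random position in a random constraint, or $W$ if there are no constraints. For a rational constant $0<\eta\le\gamma/8$, use the weights $(1-\eta)W+\eta W_0$. The new list consists of all vectors $(1-\eta)\mu+\eta\mu_0$, where $\mu\in\mathcal P$ and $\mu_0$ is a distribution on $S$ with the denominator of $W_0$. Completeness is immediate.

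For soundness, suppose an assignment violates at most a $\gamma'$ fraction of the constraints and is within $\gamma'$ of the new list. The variables with values outside $S$ have $W$-weight at most $2\gamma'$. They occur in at most a $k\gamma'/\eta$ fraction of the constraints. Move them to any value in $S$. The resulting assignment violates at most a $\gamma'+k\gamma'/\eta$ fraction, and its $W$-profile is within $5\gamma'+4\eta$ of $\mathcal P$. For small $\gamma'$ both quantities are at most $\gamma$. Hence $\Gamma'$ is hard.

\emph{Expanding the definitions.} Now take a reduction for $\Gamma'$, again with list $\mathcal P$ and gap $\gamma\le1$. Replace each constraint by its definition, giving the quantified variables weight zero. Write $D=\{a_1,\dots,a_q\}$, and add variables $z_1,\dots,z_q$, where $z_i$ has weight $w_i=4^{q+1-i}$. The old variables keep total weight $1$. Replace each constraint $x=a_i$ by $x=z_i$, and each $\mu\in\mathcal P$ by $\mu+\sum_iw_i\mathbf 1_{\{a_i\}}$.

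Finally, identify variables that are joined by equality constraints, adding their weights, and divide all weights and targets by $w=1+\sum_iw_i$. The result is an instance over $\Gamma$. Completeness is again immediate.

An assignment to this instance lifts to an assignment before identification that satisfies all the equalities. Suppose its unnormalized profile is within $\gamma$ of an unnormalized target. We show by induction that $z_i$ has value $a_i$. This value must receive mass at least $w_i-1$. The variables $z_1,\dots,z_{i-1}$ have other values, and all variables apart from $z_1,\dots,z_i$ have total weight $(w_i-1)/3$. So $z_i$ has value $a_i$.

Consequently all constraints $x=a_i$ hold, and the profile of the old variables is within $\gamma$ of $\mathcal P$. If each definition has at most $L$ conjuncts, the violated fraction of the old constraints is at most $L$ times that of the new ones. So $\Gamma$ is hard with gap $\gamma/\max(w,L)$.
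\end{proof}

\end{document}
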